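\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\numberwithin{equation}{section}
\def\C{\mathbb C}
\def\g{\mathfrak g}
\def\dd{\mathfrak d}
\def\A{{\cal A}}
\def\cO{{\cal O}}
\def\cR{{\cal R}}
\def\cM{{\cal M}}
\def\ot{\otimes}
\def\Hom{\mathop{\rm Hom}\nolimits}
\def\End{\mathop{\rm End}\nolimits}
\def\Lie{\mathop{\rm Lie}\nolimits}
\def\Ad{\mathop{\rm Ad}\nolimits}
\begin{document}
\begin{center}
{\Large\bf Quantum groups with a numerical parameter}\\[2mm]
{\Large\bf for all finite dimensional Lie bialgebras}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Every finite dimensional complex Lie bialgebra $\g$ is shown to have a
non-formal quantisation. Let $G$ be the algebraic group generated by
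$\g$ in a faithful representation of the double. We construct a
finitely generated Hopf algebra, flat over an algebraic curve, whose
fibre at one point is the Poisson Hopf algebra of functions on $G$. It
is determined by one finite $R$-matrix, which agrees with that of
Etingof and Kazhdan to any prescribed order. Outside a countable set
of points the fibres are domains of Gelfand-Kirillov dimension
$\dim G$, and their spaces of intertwiners have the classical
dimensions. An example shows that $G$ cannot be replaced by an
arbitrary algebraic Poisson group with Lie bialgebra $\g$.
\end{abstract}

\section{Introduction}

The Jordanian quantum group $SL_h(2)$ \cite{Zak} and the quantum
algebra ${\cal U}_h(sl(2))$ \cite{Ohn} share an important property
with their standard counterparts: the deformation parameter may be
taken to be a complex number. This is what allows one to study their
representations as ordinary matrices, and to compute Clebsch-Gordan
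coefficients, as Van der Jeugt did in \cite{VdJ}. It is natural to ask
which Lie bialgebras have a quantisation of this kind.

Drinfeld's problem of quantising an arbitrary Lie bialgebra \cite{Dr}
was solved by Etingof and Kazhdan \cite{EK1}, who also treated Poisson
algebraic groups \cite{EK2}. Their answer is a formal power series in
$h$, and Kontsevich \cite{Ko} has stressed how far such an answer is
from an algebra of finite type. Numerical quantisations have been
obtained for special classes. These include the quasitriangular
structures on simple Lie algebras \cite{ESS}, the extended Jordanian
twists \cite{KLM}, and triangular $r$-matrices with one leg in the
unipotent radical, for which the series terminate \cite{EG}. Twists of
connected solvable groups are studied in \cite{Ge}. As far as we know,
there is no result for a general Lie bialgebra.

The purpose of this paper is to remove all restrictions on the Lie
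bialgebra $\g$. We show that the Etingof-Kazhdan quantisation has a
finitely generated form, whose classical limit is an algebraic group
$G$ with a Zariski dense subgroup of Lie algebra $\g$. We then show that
this form can be approximated by an algebraic family of complex Hopf
algebras (Theorem~\ref{main}). The main difficulty is the size of these
algebras. Matrix elements which are dependent at $h=0$ may become
independent for $h\neq0$, and for some Poisson groups this forces the
dimension to jump. We prove that there is no jump for $G$.

Section~2 fixes the notation and recalls what is needed from
\cite{EK1}. In Section~3 we prove that every subrepresentation on which
$\g$ acts by commuting operators survives quantisation. In Section~4
such subrepresentations are located in the tensor product with an
auxiliary module, and this bounds the number of independent matrix
elements. Numerical values of the parameter are introduced in
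Section~5. Section~6 contains applications and the example with a jump.
One lemma on algebraic groups is proved in the Appendix.

Several tools are borrowed. Dividing a matrix bialgebra \cite{FRT} by
the radical of its $R$-form is dual to Radford's passage to a minimal
quasitriangular Hopf algebra \cite{Ra}. Section~3 treats Verma modules
as coalgebras, following \cite{EK1,Se}. The auxiliary module is a finite
dimensional substitute for a Verma module. For semisimple Lie algebras
such substitutes were used by Kazhdan and Lusztig \cite{KL}.

\section{Definitions and relation to the formal quantisation}

Let $\g$ be a finite dimensional Lie bialgebra over $\C$, and
$\dd=\g\oplus\g^*$ its double. With dual bases $x_a$ of $\g$ and $x^a$
of $\g^*$, put
\[
r=\sum_a x_a\ot x^a,\qquad \Omega=r+r_{21}.
\]
The cobracket of $\g$ is $x\mapsto[x\ot1+1\ot x,r]$.

Fix a faithful finite dimensional $\dd$-module $V$ with an invariant
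nondegenerate symmetric form. One exists by Ado's theorem, after adding
the dual module. Let $G\subset O(V)$ be the smallest algebraic group
whose Lie algebra contains $\g$. It is connected. Its algebra of
functions $\cO(G)$ is generated by the entries of a matrix
$t=(t_{ij})$, and the Poisson bracket which integrates the cobracket is
\begin{equation}
\{t_1,t_2\}=t_1t_2\,r-r\,t_1t_2. \label{bracket}
\end{equation}
For a closed subvariety $Z\subset\End V$, the functions of degree at
most $n$ form a space $\cO(Z)_n$ whose dimension grows like
$n^{\dim Z}$.

We recall the construction of \cite[Sections~2--4]{EK1}. Let $\cM$ be
the category of $\dd$-modules with morphisms
$\Hom_\dd(\cdot,\cdot)[[h]]$. Its associativity morphisms, which we
omit from formulas, are $\Phi(h\Omega_{12},h\Omega_{23})$. Here $\Phi$
is a Drinfeld associator, so that $\Phi(0,B)=1$. Let $M_+$ and $M_-$ be
induced from the trivial modules of $\g$ and $\g^*$, with generators
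$1_+$ and $1_-$. The map
\[
i:M_+\to M_+\ot M_+,\qquad i(1_+)=1_+\ot1_+,
\]
makes $M_+$ a coalgebra in $\cM$. The module $X=M_+\ot M_-$ is free on
$1_+\ot1_-$, so $F(W)=\Hom_\cM(X,W)$ is identified with $W[[h]]$. We use
three results of \cite{EK1}.
\begin{itemize}
\item[(E1)] The functor $F$ has a tensor structure which is the
identity modulo $h$. This makes $\End F=U(\dd)[[h]]$ a quasitriangular
Hopf algebra $U_h(\dd)$, with $\cR\equiv1+hr \bmod h^2$.
\item[(E2)] The operators $v\mapsto v\circ(1\ot x)\circ(i\ot1)$ on
$F(W)$, for $x\in F(M_-)$, form a Hopf subalgebra $U_h(\g)$. It is a
quantisation of $\g$, and reduces to $U(\g)\subset U(\dd)$ modulo $h$.
\item[(E3)] The first leg of $\cR$ lies in $U_h(\g)$.
\end{itemize}
Denote by $R_0$ the matrix of $\cR$ on $V\ot V$.

Next we attach a bialgebra to any matrix $R\in\End(V\ot V)\ot K$. The
ring $K$ will be $\C$, a ring of power series in one variable, or the
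ring of functions on a smooth affine curve. Let $T$ be the free
$K$-algebra on the $t_{ij}$, with
$\Delta t_{ij}=\sum_k t_{ik}\ot t_{kj}$. Let $T_n$ be its part of degree
at most $n$. Writing $\Delta a=\sum a'\ot a''$, define a pairing on $T$
by $\langle t_1,t_2\rangle=R$,
$\langle a,1\rangle=\langle1,a\rangle=\varepsilon(a)$ and
\[
\langle ab,c\rangle=\sum\langle a,c'\rangle\langle b,c''\rangle,\qquad
\langle a,bc\rangle=\sum\langle a',c\rangle\langle a'',b\rangle .
\]
Put
\begin{equation}
I(R)=\{a\in T:\langle a,T\rangle=0\},\qquad \A(R)=T/I(R).
\end{equation}
The algebra $\A(R)$ is torsion free, hence flat over $K$. Products of
the functionals $\langle\cdot,b\rangle$ therefore separate the elements
of $\A(R)\ot\A(R)$, and so $\A(R)$ is a bialgebra. Let $d_n(R)$ be the
rank of the image of $T_n$ in $\A(R)$. On each $T_n$ the ideal $I(R)$ is
cut out by finitely many linear equations, so the construction commutes
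with flat extensions of $K$.

Each $V^{\ot m}$ is a comodule over $\A(R)$. A linear map between two
such tensor powers is a comodule map if and only if it commutes with
the operators
\[
L_{ij}=\langle t_1\cdots t_m,\,t_{ij}\rangle .
\]
These are the entries of $R_{10}\cdots R_{m0}$ with respect to the
factor $0$.

\begin{lemm}\label{lower}
Let $K=\C[[h]]$ and $R\equiv1+hr\bmod h^2$. Then the reduction modulo
$h$ of any element of $I(R)$ vanishes on $G$. For $R=R_0$, the algebra
$\A(R_0)$ is the subalgebra of $U_h(\g)^*$ generated by the matrix
elements of $F(V)$.
\end{lemm}

Indeed, $h^{-1}(L_{ij}-\delta_{ij})$ reduces modulo $h$ to the action of
\[
y_{ij}=\sum_a t_{ij}(x^a)\,x_a .
\]
The $y_{ij}$ span $\g$, because $\g^*$ acts faithfully on $V$. Pair an
element $a\in I(R)$ with products of the $h^{-1}(t_{ij}-\delta_{ij})$.
This shows that the reduction of $a$ is annihilated by $U(\g)$. It
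therefore vanishes on the group generated by $\exp\g$, which is dense
in $G$.

For $R=R_0$ the pairing is evaluation on $\cR$. By (E3), the
functionals $h^{-1}\langle\cdot,t_{ij}-\delta_{ij}\rangle$ are given by
elements of $U_h(\g)$. These reduce to the $y_{ij}$, so they generate
$U_h(\g)$ topologically. Thus $I(R_0)$ is the kernel of
$T\to U_h(\g)^*$.

\section{Representations with commuting generators}

Every $\dd$-module $W$ gives a $U_h(\g)$-module $F(W)$. The
construction says nothing directly about the $\g$-submodules of $W$.
The following class of submodules will be sufficient.

\begin{prop}\label{abelian}
Let $W$ be a finite dimensional $\dd$-module, and $M\subset W$ a
$\g$-submodule with $[\g,\g]M=0$. Let $A$ be the unital algebra of
operators on $M$ generated by $\g$. Then $F(W)$ has a
$U_h(\g)$-submodule $M_h$ with the following properties.
\begin{itemize}
\item It is free of rank $\dim M$ over $\C[[h]]$, and reduces to $M$
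modulo $h$.
\item Its matrix elements span a $\C[[h]]$-module of rank at most
$\dim A$.
\item If $\g M=0$, then $U_h(\g)$ acts on $M_h$ by the counit.
\end{itemize}
\end{prop}

To prove this, let $M$ at first be any finite dimensional $\g$-module
annihilated by $[\g,\g]$. Consider
\[
N=U(\dd)\ot_{U(\g)}M,
\]
and the $\dd$-linear map $\delta_N:N\to M_+\ot N$ with
$\delta_N(m)=1_+\ot m$ for $m\in M$.

We claim that $\delta_N$ makes $N$ an $M_+$-comodule in $\cM$. It is
enough to show that the associator fixes $1_+\ot1_+\ot m$. Let $M_+^\g$
be the space of $\g$-invariant vectors, and consider
\begin{equation}
M_+^\g\ot M_+^\g\ot M\subset M_+\ot M_+\ot N. \label{subspace}
\end{equation}
Every term of $\Omega$ has a factor in $\g$, so $\Omega_{12}$ vanishes
on this subspace. For $u\in M_+^\g$ and $m\in M$ one has
\[
\Omega(u\ot m)=\sum_a x^au\ot x_am .
\]
Choose the basis $x_a$ to contain a basis of $[\g,\g]$. The terms which
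do not vanish then have $x^a$ orthogonal to $[\g,\g]$. By invariance of
the scalar product on $\dd$, such an $x^a$ satisfies
$[\g,x^a]\subset\g^\perp=\g$, and hence $x^au\in M_+^\g$. Thus
$\Omega_{23}$ preserves (\ref{subspace}). On this subspace the
associator is $\Phi(0,h\Omega_{23})=1$, which proves the claim.

The module $X$ is also an $M_+$-comodule, with coaction
$\delta_X=i\ot1$. Let
\[
P(M)\subset F(N)=\Hom_\cM(X,N)
\]
be the space of comodule morphisms. The maps $(1\ot x)\circ\delta_X$ of
(E2) are comodule endomorphisms of $X$. Therefore $P(M)$ is a
$U_h(\g)$-submodule of $F(N)$. It is functorial in $M$.

We now determine its size. The space $P(M)$ is the kernel of the first
differential in the cobar complex
\[
C^k=\Hom_\cM(X,M_+^{\ot k}\ot N).
\]
The differential is the alternating sum of the map
$v\mapsto(1\ot v)\circ\delta_X$ and the maps obtained by applying $i$ or
$\delta_N$ to one of the factors. Reduce modulo $h$ and evaluate at
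$1_+\ot1_-$. The result is the ordinary cobar complex
$M_+^{\ot k}\ot N$ of the comodule $N$, in which the first map inserts
$1_+$. By the Poincar\'e-Birkhoff-Witt theorem this comodule is cofree,
$N\cong M_+\ot M$. So the reduced complex has $H^0=M$ and $H^1=0$.
Consequently every element of $M$ lifts, order by order in $h$, to an
element of $P(M)$. It follows that $P(M)$ is free over $\C[[h]]$, with
$P(M)/hP(M)=M$.

Let $A$ be the commutative algebra generated by $\g$ on $M$. It acts by
$\g$-endomorphisms on $M$ and on the $\g$-module $A$. Hence $A[[h]]$ acts
on $P(M)$ and on $P(A)$, commuting with $U_h(\g)$. The module $P(A)$ is
free over $\C[[h]]$ and reduces to $A$, so it is free of rank one over
$A[[h]]$. Thus $U_h(\g)$ acts on $P(A)$ through a homomorphism
\begin{equation}
U_h(\g)\to A[[h]]. \label{hom}
\end{equation}
A surjection $A^k\to M$ induces a surjection $P(A)^k\to P(M)$, by
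Nakayama's lemma. So the action on $P(M)$ also factors through
(\ref{hom}).

Finally, an inclusion $M\subset W$ gives a $\dd$-linear map $N\to W$.
This induces a $U_h(\g)$-linear map $P(M)\to F(W)$ which reduces to the
inclusion. Its image $M_h$ has the first two properties. If $\g M=0$
then $A=\C$, and (\ref{hom}) is a character which does not depend on
$M$. The case $M=W=\C$ shows that it is the counit. This proves
Proposition~\ref{abelian}.

\section{Tensor products and the number of matrix elements}

Put $W_n=\C\oplus V\oplus\cdots\oplus V^{\ot n}$. By Lemma~\ref{lower},
$d_n(R_0)$ is the rank of the span of the matrix elements of $F(W_n)$ on
$U_h(\g)$. We estimate it by tensoring $W_n$ with an auxiliary module,
so that Proposition~\ref{abelian} applies. This module is supplied by
the following purely classical statement, proved in the Appendix.

\begin{lemm}\label{aux}
There is a constant $C$ such that for every $n\geq1$ one can find
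\begin{itemize}
\item a finite dimensional $\dd$-module $Y$ and a subspace
$Y_0\subset Y^*$,
\item a $\g$-submodule $M\subset W_n\ot Y$ with $[\g,\g]M=0$,
\end{itemize}
for which the contraction $M\ot Y_0\to W_n$ is surjective and
\[
\dim A\cdot\dim Y\cdot\dim Y_0\leq C\,n^{\dim G}.
\]
Here $A$ is the algebra generated by $\g$ on $M$.
\end{lemm}

\begin{prop}\label{growth}
For all $n\geq1$ one has $d_n(R_0)\leq C\,n^{\dim G}$.
\end{prop}

For the proof, identify $F(W_n\ot Y)$ with $F(W_n)\ot F(Y)$ by (E1), and
let $M_h$ be the submodule given by Proposition~\ref{abelian}. Give
$F(Y)^*$ the dual module structure for which evaluation on
$F(Y)\ot F(Y)^*$ is a module map. Contraction is then a module map
\[
p:M_h\ot F(Y)^*\to F(W_n).
\]
Its restriction to $M_h\ot Y_0[[h]]$ is surjective modulo $h$, and hence
surjective. So the matrix elements of $F(W_n)$ are spanned by the
functionals
\[
x\mapsto \xi\bigl(x\cdot p(\mu\ot\eta)\bigr)
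=(\xi\circ p)\bigl(\Delta(x)(\mu\ot\eta)\bigr),
\]
with $\xi\in F(W_n)^*$, $\mu\in M_h$ and $\eta\in Y_0$.

Each of these is a sum of products of two factors in $U_h(\g)^*$. The
first factor is a matrix element of $M_h$, and these span a module of
rank at most $\dim A$. The second is a coordinate of $x\eta$, and these
span a module of rank at most $\dim Y\cdot\dim Y_0$. The proposition now
follows from Lemma~\ref{aux}.

\section{Numerical values of the parameter}

We first collect the properties of $R_0$ which are needed, in a form
that involves only polynomial identities.

By Chevalley's theorem, $G$ is the stabiliser in $O(V)$ of a line
$\C\bar v$ in a finite direct sum $W$ of tensor powers of $V$. Let $t_W$
be the matrix of the corresponding $T$-comodule. Let
$\bar E\in V\ot V$ be the inverse of the invariant form. Consider the
following conditions on a matrix $R$, two square matrices $E,E'$ and a
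vector $v\in W\ot K$.
\begin{itemize}
\item[(P1)] The entries of $R\,t_1t_2-t_2t_1R$ lie in $I(R)$.
\item[(P2)] One has $EE'=1$. The entries of $tEt^{\rm T}-E$ and
$t^{\rm T}E't-E'$ pair to zero with $T$, on either side.
\item[(P3)] The coordinates of $(t_Wv)\wedge v$ lie in $I(R)$.
\item[(P4)] One has $d_n(R)\leq Cn^{\dim G}$ for all $n\geq1$.
\item[(P5)] For all $m$ and $n$, the comodule maps
$V^{\ot m}\to V^{\ot n}$ form a module of rank at least
$\dim\Hom_G(V^{\ot m},V^{\ot n})$.
\end{itemize}
Each condition is a set of polynomial equations in the entries of
$R,E,E',v$. For (P4) and (P5) these equations are the vanishing of
minors. Pairing the entries in (P1) with $t$ gives the Yang-Baxter
equation for $R$.

\begin{prop}\label{formal}
Over $\C[[h]]$ there are $E\equiv\bar E$, $E'$ and $v\equiv\bar v$
modulo $h$ which, together with $R_0$, satisfy {\rm(P1)--(P5)}.
\end{prop}

Condition (P1) expresses $\cR\Delta=\Delta^{\rm op}\cR$. Applying $F$ to
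the $\dd$-invariant tensor $\bar E$ gives a $U_h(\dd)$-invariant tensor
$E$, so $tEt^{\rm T}=E$ in $U_h(\dd)^*$. There the matrix $t$ is
invertible, by the antipode. Its inverse is thus $Et^{\rm T}E^{-1}$, and
(P2) follows with $E'=E^{-1}$.

The line $\C\bar v$ is a $\g$-submodule annihilated by $[\g,\g]$, so
Proposition~\ref{abelian} gives (P3). Condition (P4) is
Proposition~\ref{growth}. For (P5), apply Proposition~\ref{abelian} to
the $\g$-invariants in $V^{\ot(m+n)}$, and use $E'$ to turn invariant
tensors into intertwiners.

\begin{prop}\label{fibre}
If {\rm(P2)} holds, then $\A(R)$ is a Hopf algebra. Suppose moreover
that $K=\C[[h]]$, that {\rm(P1)} and {\rm(P3)} hold, and that
\[
R\equiv1+hr \bmod h^2,\qquad E\equiv\bar E,\quad v\equiv\bar v \bmod h .
\]
Then $\A(R)/h\A(R)=\cO(G)$, and the induced Poisson bracket is
{\rm(\ref{bracket})}.
\end{prop}

The quotient of $T$ by the relations in (P2) is the Hopf algebra of a
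bilinear form \cite{DVL}. Its antipode $t\mapsto Et^{\rm T}E'$ is
bijective. The pairing descends to this quotient in both arguments. A
skew pairing of Hopf algebras is unchanged when the antipode is applied
to both arguments. So the antipode preserves the radical, and passes to
$\A(R)$.

Now reduce modulo $h$. By (P1) the generators commute. By (P2) and (P3)
they satisfy the equations of the stabiliser of $\C\bar v$ in $O(V)$.
This stabiliser is a group scheme in characteristic zero, hence reduced,
and so it equals $G$. Thus $\A(R)/h\A(R)$ is a quotient of $\cO(G)$. By
Lemma~\ref{lower} it is all of $\cO(G)$. The terms of order $h$ in (P1)
give (\ref{bracket}).

We can now state the main result.

\begin{theo}\label{main}
Let $\g$ be any finite dimensional complex Lie bialgebra, and let $V$
and $G$ be as in Section~2.
\begin{itemize}
\item[\rm(i)] The matrix elements of $F(V)$ generate a Hopf algebra
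$\A(R_0)\subset U_h(\g)^*$ over $\C[[h]]$. Its reduction modulo $h$ is
the Poisson Hopf algebra $\cO(G)$. The ranks $d_n(R_0)$ lie between two
positive multiples of $n^{\dim G}$.
\item[\rm(ii)] For every integer $\ell\geq2$ there are a smooth affine
curve $S$, a point $0\in S$ with local parameter $h$, and a solution $R$
of the Yang-Baxter equation on $V\ot V$ with entries regular on $S$, such
that $R\equiv R_0\bmod h^\ell$. The algebra $\A=\A(R)$ is a finitely
generated Hopf algebra, flat over $\cO(S)$. Its fibre at $0$ is the
Poisson Hopf algebra $\cO(G)$.
\item[\rm(iii)] Every fibre $\A_s$ has Gelfand-Kirillov dimension at
most $\dim G$. For all $s$ outside a countable subset of $S$, one has
$\A_s=\A(R(s))$. This Hopf algebra is a domain of Gelfand-Kirillov
dimension $\dim G$, and for all $m$ and $n$
\[
\dim\Hom^{\A_s}(V^{\ot m},V^{\ot n})=\dim\Hom_G(V^{\ot m},V^{\ot n}).
\]
\end{itemize}
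\end{theo}

Part (i) follows from Lemma~\ref{lower} and Propositions~\ref{formal}
and~\ref{fibre}. The lower bound holds because the image of $T_n$ maps
onto $\cO(G)_n$, so that
\begin{equation}
d_n\geq\dim\cO(G)_n. \label{low}
\end{equation}

For (ii), note that (P1)--(P5) are equivalent to finitely many
polynomial equations, by Hilbert's basis theorem. We use Artin's
approximation theorem \cite{Ar}: if a finite system of polynomial
equations has a solution in $\C[[h]]$, then it has a solution in
algebraic power series which agrees with the given one modulo $h^\ell$.
Apply this to the solution of Proposition~\ref{formal}. The new series,
together with $h$, generate the function field of a smooth curve. The
embedding of this field in $\C((h))$ defines a point $0$ at which $h$ is
a local parameter. Let $S$ be an affine neighbourhood of $0$ on which
all the series are regular. Proposition~\ref{fibre}, applied over
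$\cO(S)$ and over its completion at $0$, gives (ii). Inequality
(\ref{low}) holds for $R$ as well.

We turn to (iii). The image of $T_n$ in $\A$ is a projective module of
rank $d_n(R)$. Hence the part of degree at most $n$ in any fibre has
dimension at most $d_n(R)$, and (P4) gives the first assertion. For
fixed $n$, the pairing on $T_n\times T$ has rank $d_n(R)$ at all but
finitely many points. Remove these points for every $n$. At the
remaining points $\A_s=\A(R(s))$ and $d_n(R(s))=d_n(R)$. By (P4) and
(\ref{low}), the Gelfand-Kirillov dimension is then $\dim G$.

The intertwiners are the solutions of a finite linear system, namely
commutation with the operators $h^{-1}(L_{ij}-\delta_{ij})$. At $h=0$
this system expresses $\g$-equivariance. Its generic solution space
therefore has at most the classical dimension, and by (P5) exactly that
dimension. For each pair $m,n$ the dimension jumps at only finitely many
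points, which we remove.

It remains to exclude zero divisors. Extend scalars to $\C[[h^{1/e}]]$,
for any $e\geq1$. A nonzero element of the extended algebra has a nonzero
pairing with some element of $T$, so it is not divisible by all powers
of $h$. The reduction $\cO(G)$ is a domain, so the extended algebra is a
domain. Thus $\A$ remains a domain over an algebraic closure of
$\C((h))$.

Now fix $n$, and work away from the finitely many points at which the
pairing on $T_n$ or $T_{2n}$ drops rank. The pairs of nonzero elements
of degree at most $n$ with product zero define a closed subset of a
product of two projective bundles. Its image in the curve is closed and
does not contain the generic point, so it is finite. Removing these sets
for all $n$ completes the proof of Theorem~\ref{main}.

\section{Examples and conclusion}

In general the Lie algebra of $G$ may be larger than $\g$. For a large
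class of groups this can be avoided.

\begin{coro}
Let $Q$ be a connected affine algebraic Poisson group with no nontrivial
homomorphism to $\C^*$. Then Theorem~\ref{main} holds with a group $G$
which is isogenous to $Q$ and has the same Lie bialgebra.
\end{coro}

Indeed, the Lie algebra $\g$ of $Q$ is the semidirect product of a
semisimple algebra and the Lie algebra $\mathfrak u$ of the unipotent
radical. The action of $\g$ on $\dd$ integrates to an algebraic action
of $Q$, so $\mathfrak u$ acts nilpotently on $\dd$. By a theorem of
Hochschild \cite{Ho}, $\dd$ has a faithful finite dimensional module in
which all ad-nilpotent elements act nilpotently. If $V$ is the sum of
this module and its dual, then $\g$ is algebraic in $\End V$. The group
$G$ has the same unipotent radical as $Q$ and an isogenous Levi factor.

The corollary covers every algebraic Poisson structure on a semisimple
group, on a unipotent group, and on the complex Poincar\'e and Galilei
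groups in dimension at least four. It is not assumed that the structure
comes from an $r$-matrix on $\g$.

For reductive $G$, part (iii) contains the Clebsch-Gordan series. The
algebras of intertwiners of $W_n$ form a flat family near $0$, with
semisimple fibre at $0$. For general $s$ they are therefore semisimple,
with the same block sizes and multiplicities. Their commutant has
dimension $\dim\cO(G)_n$, so by (\ref{low}) it equals the algebra
generated by the $L_{ij}$. Hence $W_n$ decomposes exactly as it does for
$G$. This is the behaviour found for ${\cal U}_h(sl(2))$ in \cite{VdJ}.

The next example shows that the bound on the dimension is a real
constraint, and that one is not free to prescribe the group.

\begin{prop}
Let $Q=\C^*\times\C^*\times\C$, with coordinates $a,b,x$ and the
multiplicative bracket
\[
\{a,b\}=xab,\qquad \{x,a\}=\{x,b\}=0 .
\]
Let $\cal B$ be a finitely generated Hopf algebra, flat over $\C[[h]]$,
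which reduces to this Poisson Hopf algebra. Then ${\cal B}[h^{-1}]$ has
Gelfand-Kirillov dimension at least $4$ over $\C((h))$.
\end{prop}

To see this, divide $\cal B$ by $\bigcap_kh^k{\cal B}$. The quotient is
a countably generated, torsion free and separated module over a complete
discrete valuation ring, hence free \cite{Ka}. Its tensor square is then
separated too, so the quotient is a Hopf algebra. We may thus assume
that $\cal B$ is free.

Lifts of $a$ and $b$ lie in a subcoalgebra ${\cal B}'$ which is a direct
summand of finite rank. The dual algebra of ${\cal B}'$ reduces modulo
$h$ to a product of algebras $\C[y]/(y^k)$. By Nakayama's lemma it is
generated by one element, so it has the form $\C[[h]][y]/(p)$ with $p$
monic. The roots of $p$ in a ring $\C[[h^{1/e}]]$ give grouplike
elements $\alpha$ and $\beta$ which reduce to $a$ and $b$.

For $k\geq1$, the element $h^{-1}(\alpha^k\beta^k-\beta^k\alpha^k)$
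reduces to $k^2xa^kb^k\neq0$. So the group generated by $\alpha$ and
$\beta$ has no abelian subgroup of finite index. By the theorems of
Gromov and Bass \cite{Gr,Ba}, its growth has degree at least $4$.
Distinct grouplike elements are linearly independent, and the
proposition follows.

The same Lie bialgebra also belongs to the additive group $\C^3$. That
group is quantised by the enveloping algebra of the Heisenberg Lie
algebra, of dimension $3$.

Some questions are left open. The family in (ii) agrees with the
Etingof-Kazhdan quantisation to an arbitrary finite order. We do not
prove that the latter converges, and we obtain no closed formulas such
as those of \cite{VdJ}. We have not shown that the algebras $\A_s$ are
noetherian. Finally, it would be interesting to know whether characters
with a nonzero Poisson bracket, as in the last example, are the only
obstruction to quantising a prescribed algebraic Poisson group without
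a jump in dimension.

\section*{Appendix}
\renewcommand{\theequation}{A.\arabic{equation}}
\setcounter{equation}{0}

Here we prove Lemma~\ref{aux}. Let $G^*$ and $D$ be the smallest
algebraic subgroups of $O(V)$ whose Lie algebras contain $\g^*$ and
$\dd$. We use the following standard facts \cite[\S7]{Bo}. The
commutator subgroups of $G$, $G^*$ and $D$ have Lie algebras $[\g,\g]$,
$[\g^*,\g^*]$ and $[\dd,\dd]$. A Lie algebra generated by algebraic
subalgebras is algebraic.

The space $\Lie G+\Lie G^*$ contains $[\dd,\dd]$, so it is a subalgebra
of $\Lie D$. It is algebraic and contains $\dd$, so it equals $\Lie D$.
The groups $G/[G,G]$ and $G^*/[G^*,G^*]$ are products of one-dimensional
groups. The Lie algebras of all these factors therefore span
\[
\Lie D\big/\bigl([\g,\g]\oplus[\g^*,\g^*]\bigr).
\]
Select factors which give a basis of this quotient. Their preimages are
closed connected subgroups
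\[
[G,G]\subset H\subset G,\qquad [G^*,G^*]\subset H'\subset G^*,
\]
whose Lie algebras satisfy $\Lie D=\mathfrak h\oplus\mathfrak h'$. In
particular $H$ is normal in $G$, and $\Gamma=H\cap H'$ is finite.

For $z\in D$ let $f(z)$ be the determinant of
$\Ad_z:\mathfrak h'\to\Lie D/\mathfrak h$, normalised by $f(1)=1$. Then
\[
f(gzg')=\chi(g)f(z)\chi'(g')\qquad(g\in G,\ g'\in H')
\]
for characters $\chi$ of $G$ and $\chi'$ of $H'$. One has $f(z)\neq0$
if and only if the double coset $HzH'$ is open. Since $D$ is
irreducible, the set $D_0=\{f\neq0\}$ is exactly $HH'$. It is the
quotient of $H\times H'$ by $\Gamma$. So restriction to $H$ gives an
isomorphism of right invariants
\begin{equation}
\cO(D)[f^{-1}]^{H'}\cong\cO(H)^\Gamma . \label{cell}
\end{equation}

We need a linear bound on degrees in (\ref{cell}). The algebra of
polynomials on $\End V$ invariant under right multiplication by
$\Gamma$ has finitely many homogeneous generators. By averaging, every
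$\Gamma$-invariant element of $\cO(H)_k$ is a polynomial of degree at
most $k$ in these generators. Each generator corresponds under
(\ref{cell}) to a fixed fraction with a power of $f$ as denominator.
Hence there are integers $c,c'$ with the following property. If
$\varphi$ corresponds to an element of $\cO(H)_k^\Gamma$, then
\begin{equation}
f^{ck}\varphi\in\cO(D)_{c'k}. \label{degree}
\end{equation}

Choose $n_0$ so that $U=W_{n_0}$ contains every irreducible
representation of $\Gamma$. Put $k=n+n_0$ and $m=ck$, and define
\[
Y'=\{y\in\cO(D)_{c'k}:\ y(zg')=\chi'(g')^m\,y(z)\ \hbox{ for }g'\in H'\}.
\]
This is a $D$-module under left translation. We take
\[
Y=U\ot Y',\qquad Y_0=U^*\ot{\rm ev}_1,
\]
where ${\rm ev}_1$ is evaluation at the identity. Let $M$ be the
subspace of $W_n\ot Y$ on which $H$ acts by the character $\chi^{-m}$.
It is stable under $G$, and $[G,G]$ acts trivially on it.

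For $u\in(W_n\ot U)^\Gamma$, define $\varphi_u:D_0\to W_n\ot U$ by
\[
\varphi_u(gg')=gu\qquad(g\in H,\ g'\in H').
\]
The coordinates of $\varphi_u$ correspond under (\ref{cell}) to elements
of $\cO(H)_k^\Gamma$. By (\ref{degree}), $f^m\varphi_u$ lies in
$W_n\ot Y$. It belongs to $M$, because
$\varphi_u(gz)=g\varphi_u(z)$ for $g\in H$. Its value at the identity is
$u$. Since $U$ contains the dual of every $\Gamma$-constituent of $W_n$,
the contractions of the tensors $u$ with $U^*$ span $W_n$. Thus
$M\ot Y_0\to W_n$ is surjective.

It remains to count dimensions. First, $\dim Y_0\leq\dim U$, which does
not depend on $n$. Next, $HH'$ is dense in $D$, so an element of $Y'$ is
determined by its restriction to $H$. Therefore
\[
\dim Y\leq\dim U\cdot\dim\cO(H)_{c'k}=O(n^{\dim H}).
\]

Finally, $\dim A$ is the dimension of the space of matrix elements of
the $G$-module $M$, because the group generated by $\exp\g$ is dense in
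$G$. Since $D\subset O(V)$, inversion is linear in the matrix entries.
So these matrix elements have degree at most $k+c'k$. They are multiplied
by $\chi^{-m}$ under translation by $H$. Fix a closed subvariety
$Z\subset G$ of dimension $\dim G-\dim H$ which dominates $G/H$. The
matrix elements are determined by their restrictions to $Z$, so
\[
\dim A\leq\dim\cO(Z)_{k+c'k}=O(n^{\dim G-\dim H}).
\]
The product of the three estimates is $O(n^{\dim G})$, as required.

\end{document}
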